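\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{indentfirst}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Burnside problem for simple totally disconnected, locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent The basic obstruction to a totally disconnected, locally compact group being elementary is a non-discrete, compactly generated, topologically simple subquotient. We prove that such a simple group is never a torsion group, and never has a torsion open subgroup. It follows that a compactly generated, locally compact torsion group is compact or has an infinite discrete quotient.
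\end{abstract}

\section{Introduction}

A totally disconnected, locally compact (t.d.l.c.) second countable group is \emph{elementary}, in the sense of Wesolek \cite{Wes15}, if it can be reached from profinite and discrete groups by extensions and increasing unions of open subgroups. Elementary groups can be complicated: Silva \cite{Sil23} constructs examples of decomposition rank up to $\omega^\omega+1$. They are, however, never in the class $\mathcal{S}$ of non-discrete, compactly generated, topologically simple t.d.l.c.~groups, and have no subquotient in it. The place of $\mathcal{S}$ in the general theory is shown by the following theorem of Caprace and Monod.

\begin{theorem}[{\cite[Theorem A]{CM11}}]\label{thm:CM}
Let $G$ be a compactly generated t.d.l.c.~group. Then $G$ is compact, or $G$ has an infinite discrete quotient, or some closed cocompact normal subgroup of $G$ has a quotient in $\mathcal{S}$.
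\end{theorem}

The familiar groups in $\mathcal{S}$, such as $\mathrm{PSL}_n(\mathbb{Q}_p)$ and the Neretin groups, have elements that strictly contract compact subgroups, and much of their theory depends on this. Finitely generated simple groups can behave very differently, as the infinite simple groups of finite exponent show \cite{Ol82}. Two problems in the list \cite[Sections 5 and 9]{CM18} ask whether the non-discrete world also contains groups without such dynamics.

\begin{question}\label{q:1}
Is there a group in $\mathcal{S}$ whose closed subgroups are all unimodular?
\end{question}

\begin{question}\label{q:2}
Is a second countable t.d.l.c.~group elementary if its closed subgroups are all unimodular?
\end{question}

Every locally compact torsion group is unimodular. So the first case to decide is the Burnside problem for $\mathcal{S}$: a torsion group in $\mathcal{S}$ would settle both questions at once. We show that there is no such group, even if only an open subgroup is required to be torsion.

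\begin{main}
Let $G\in\mathcal{S}$. Then every open subgroup of $G$ contains an element of infinite order.
\end{main}

\begin{coro}\label{cor:quotient}
Let $G$ be a compactly generated, locally compact group with an open torsion subgroup. Then $G$ is compact or has an infinite discrete quotient.
\end{coro}

Thus every counterexample to the Burnside problem among locally compact groups maps onto a discrete counterexample. Compact generation cannot be dropped from the Main Theorem. The union of the groups $\mathrm{Sym}(2n)\times\prod_{i>n}\langle(2i-1\ \,2i)\rangle$ is non-discrete, topologically simple and torsion (compare \cite{Wil07}).

The closest earlier results concern solubility. Willis proved that no open subgroup of a group $G\in\mathcal{S}$ is soluble \cite{Wil07}. Barnea, Ershov and Weigel proved that no non-trivial element of $G$ has open centralizer \cite{BEW11}, and Caprace, Reid and Willis that no non-trivial abelian compact subgroup has open normalizer \cite[Theorem A]{CRW17}. For a general word, \cite{Wes13} shows that either the word is a law on an open subgroup or its verbal subgroups have trivial centralizer, without excluding the first case. Existing methods give the Main Theorem in two situations. If a compact open subgroup is topologically finitely generated, Zelmanov's theorem \cite{Zel92} applies. If the centralizer lattice is non-trivial, then $G$ has a faithful micro-supported action \cite[Theorem J]{CRW17} and Ab\'ert's method \cite{Ab05} applies. A general group in $\mathcal{S}$ need not have either property.

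Our proof is organized by one numerical invariant. Let $U_n$ be the fixator of a ball of radius $n$ in a Cayley--Abels graph of $G$, let $U=U_0$, and call $a(n)=\log_2|U:U_n|$ the \textbf{local growth}. We say that $a$ is \textbf{superpolynomial} if $a(n)/n^k\to\infty$ for every $k$, and \textbf{exponential} if $\liminf a(n)^{1/n}>1$. Every group in $\mathcal{S}$ satisfies at least one of the two hypotheses below.

\begin{theorem}\label{thm:alternative}
Let $G\in\mathcal{S}$.
\begin{enumerate}[(1)]
\item If $a$ is not exponential, then there is $d$ such that Haar-almost every $d$-tuple of elements of $U$ has trivial centralizer in $U$.
\item If $a$ is superpolynomial, then for every $d$ the $d$-tuples that freely generate a free group form a comeagre subset of $G^d$. In particular, no open subgroup of $G$ satisfies a non-trivial law.
\end{enumerate}
\end{theorem}

Section 3 shows that conjugacy classes in $U/U_n$ are uniformly large, and deduces (1) by counting. The same count works inside the largest normal pro-$p$ subgroup of $U$, where it produces an infinite finitely generated subgroup. Section 4 proves a quantitative form of \cite[Theorem A]{CRW17} and uses it to find large permutation groups inside $U$. In Section 5 these large permutation groups take the place of the rigid stabilizers in Ab\'ert's argument, which gives (2). Section 6 deduces the Main Theorem and applies it to commensurated subgroups and primitive permutation groups.

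We do not answer Questions \ref{q:1} and \ref{q:2} in general. For torsion groups we answer Question \ref{q:1} and exclude all subquotients in $\mathcal{S}$, but we do not prove that torsion groups are elementary.

\section{Background}

Subsection 2.1 fixes the notation, and Subsection 2.2 collects what we need about finite and profinite groups. Logarithms are to base $2$. We write $x^g=g^{-1}xg$, $[x,y]=x^{-1}x^y$ and $x^F=\{x^f;\ f\in F\}$. A word in a set may also use inverses of its elements.

\subsection{Cayley--Abels graphs}

Until Section 6, $G$ is a group in $\mathcal{S}$ and $U$ is a compact open subgroup. Since $G$ is compactly generated, it acts vertex-transitively on a connected, locally finite graph $X$ in which $U$ is the stabilizer of a vertex $o$. This is a \textbf{Cayley--Abels graph}. A topologically simple profinite group is finite, so $G\neq U$. Hence the action is faithful. As $U$ is infinite, so is $X$. Let $\Delta\geqslant 2$ be the degree of $X$.

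We write $B(x,n)$ for the ball of radius $n$ about $x$, $G_{(x)}$ for the stabilizer of $x$, and $U_n$ for the fixator of $B(o,n)$. The groups $U_n$ are open and normal in $U$ and have trivial intersection. Put $\|g\|=d(o,go)$. This function is symmetric, subadditive, and constant on double cosets of $U$. We use the following facts without further comment:
\[
U_n^{\,g}\leqslant U_{n-\|g\|}\ \text{ for } n\geqslant\|g\|,\qquad
|G_{(x)}:G_{(x)}\cap G_{(y)}|\leqslant\Delta^{d(x,y)},\qquad
a(n)\leqslant\Delta^{n+1}\log\Delta .
\]

\begin{defi}
An element or subgroup of $G$ is \textbf{active} at a vertex $x$ if it fixes $x$ but does not fix all neighbours of $x$. We write $E=U\setminus U_1$ for the compact set of elements active at $o$.
\end{defi}

If a subgroup fixes the first vertex of a path and not the last, it is active at some vertex of the path. In particular, if it fixes $x$ and does not fix $B(x,n)$ pointwise, it is active at a vertex at distance less than $n$ from $x$. If $z$ is active at $go$, then $z^g\in E$.

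\begin{defi}
A closed normal subgroup $L$ of $U$ is \textbf{admissible} if $|L:L\cap L^g|$ is finite for all $g\in G$. We then put $a_L(n)=\log|L:L\cap U_n|$.
\end{defi}

The index $|L:L\cap L^g|$ depends only on $Ug$, so it is bounded in terms of $\|g\|$. The group $U$ is admissible, and $a_L\leqslant a_U=a$.

\begin{lemma}\label{lem:growth}
Let $L$ be admissible and $r\in\mathbb{N}$. There is $C$ such that $a_L(n+r)\leqslant C(a_L(n)+1)$ for all $n$.
\end{lemma}

\begin{proof}
We may assume $r=1$. The group $U_{n+1}$ is the intersection of $\Delta+1$ conjugates $U_n^{\,g}$ with $\|g\|\leqslant1$. For each of them, $|L:L\cap U_n^{\,g}|\leqslant|L:L\cap L^g|\cdot 2^{a_L(n)}$.
\end{proof}

\begin{lemma}\label{lem:Op}
The largest closed normal pro-$p$ subgroup $O_p(U)$ of $U$ is admissible.
\end{lemma}

\begin{proof}
Let $V$ be an open subgroup of $U$, with normal core $V_0$. Then $O_p(U)\cap V\leqslant O_p(V)$ and $O_p(V)\cap V_0\leqslant O_p(V_0)\leqslant O_p(U)$. So $O_p(U)$ and $O_p(V)$ are commensurate. Now apply this to $V=U\cap U^g$, as a subgroup of $U$ and of $U^g$.
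\end{proof}

\subsection{Finite and profinite groups}

\begin{theorem}[{Wilson \cite[Theorem 1]{Wil83}}]\label{thm:wilson}
A torsion profinite group has a finite series of closed characteristic subgroups in which each factor is a pro-$p$ group for some prime $p$, or a Cartesian product of isomorphic finite simple groups.
\end{theorem}

\begin{theorem}[Zelmanov \cite{Zel92}]\label{thm:zelmanov}
A torsion profinite group is locally finite.
\end{theorem}

\begin{theorem}[Glasby \cite{Gl89}]\label{thm:glasby}
A finite soluble group of composition length $n\geqslant1$ has derived length at most $3\log n+9$.
\end{theorem}

We also use two standard facts about a non-abelian finite simple group: its order is divisible by $4$, and its outer automorphism group is soluble. The second, like Theorem \ref{thm:wilson}, depends on the classification of finite simple groups. A finite group is \textbf{semisimple} if it is a direct product of non-abelian simple groups.

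\begin{defi}
For a profinite group $Z$, let $Z^*$ be the intersection of the open normal subgroups $N$ such that $Z/N$ is abelian or simple. Put $Z^{[0]}=Z$ and $Z^{[i+1]}=(Z^{[i]})^*$.
\end{defi}

These subgroups are closed and invariant under continuous automorphisms of $Z$. Suppose $N$ is an open normal subgroup containing $Z^*$. By compactness, $Z/N$ is a quotient of a subdirect product of finitely many finite groups that are abelian or simple. Hence $Z/N$ is the direct product of its centre and a semisimple group.

\begin{lemma}\label{lem:length}
There is an absolute constant $C_0>0$ with the following property. If $D\geqslant2$ and $N$ is an open normal subgroup of index at most $2^D$ in a profinite group $Z$, then $Z^{[h]}\leqslant N$ for all $h\geqslant C_0(\log D)^2$.
\end{lemma}

\begin{proof}
Let $Q=Z/N$ and let $R_1$ be its soluble radical. Let $S_i/R_i$ be the socle of $Q/R_i$, and $R_{i+1}/S_i$ the soluble radical of $Q/S_i$. The group $S_i/R_i$ is semisimple and has trivial centralizer in $Q/R_i$. Let $n_i$ be its number of simple factors, and suppose $n_i\geqslant1$. If $K$ is the kernel of the action of $Q$ on the set of these factors, then $K/S_i$ embeds in the product of their outer automorphism groups. So $K\leqslant R_{i+1}$, and $|S_{i+1}/R_{i+1}|$ divides $n_i!$. This order is divisible by $4^{n_{i+1}}$, while $n_i!$ is not divisible by $2^{n_i}$. Hence $n_{i+1}<n_i/2$. As $n_1\leqslant D$, we have $Q=R_i$ for some $i\leqslant2+\log D$.

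By Theorem \ref{thm:glasby}, each soluble factor of this series has derived length at most $3\log D+9$. So there are normal subgroups $Q=Q_0\geqslant\dots\geqslant Q_l=\{1\}$ of $Q$, with $l\leqslant C_0(\log D)^2$, such that each $Q_i/Q_{i+1}$ is abelian or semisimple. If $Z^{[i]}$ maps into $Q_i$, its image in $Q_i/Q_{i+1}$ is normal, so it is abelian or semisimple. Then $Z^{[i+1]}$ maps into $Q_{i+1}$.
\end{proof}

\section{Conjugacy classes and random elements}

This section makes no assumption on the local growth until Theorem \ref{thm:random}.

\subsection{Uniform normal generation}

The first lemma is a finite version of the usual argument that a subgroup of $U$ normalized by a vertex-transitive group is trivial.

\begin{lemma}\label{lem:rigid}
Let $T\subset G$ be such that $To$ contains every neighbour of $o$. If $y\in U$ and $[y,t]\in U_m$ for all $t\in T$, then $y\in U_m$.
\end{lemma}

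\begin{proof}
Suppose $y\in U_j$ with $j<m$. Then $y^t=y[y,t]\in U_j$, so $y$ fixes $B(to,j)$ pointwise for all $t\in T$. Hence $y\in U_{j+1}$.
\end{proof}

\begin{defi}
A set $\Sigma\subset G$ is \textbf{$R$-spanning} if $\|x\|\leqslant R$ for all $x\in\Sigma$, and each neighbour of $o$ equals $to$ for some word $t$ in $\Sigma$ of length at most $R$.
\end{defi}

\begin{lemma}\label{lem:spanning}
Let $\Sigma$ be $R$-spanning. If $y\in U$ and $[y,x]\in U_{m+R^2}$ for all $x\in\Sigma$, then $y\in U_m$.
\end{lemma}

\begin{proof}
We have $[y,tx]=[y,x][y,t]^x$ and $[y,x^{-1}]=([y,x]^{-1})^{x^{-1}}$. So if $t$ is a word in $\Sigma$ of length at most $R$, then $[y,t]$ is a product of conjugates of elements $[y,x]^{\pm1}$ by words of length at most $R$. These conjugates lie in $U_m$, and Lemma \ref{lem:rigid} applies.
\end{proof}

For a neighbour $x$ of $o$, let $O_x$ be the open set $\{g\in G;\ go=x\}$.

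\begin{lemma}\label{lem:uniform}
\begin{enumerate}[(1)]
\item Given finitely many non-empty open subsets of $G$, there are a finite set $F\subset G$ and an integer $R'$ such that, for every $z\in E$, each of the open sets contains a word in $z^F$ of length at most $R'$.
\item There are an integer $R$, a finite set $H\subset G$ with $\|h\|\leqslant R$ for all $h\in H$, and an open subgroup $W\leqslant U$ with the following property. If $z\in E$ and $H'$ is obtained by choosing an element $h'\in hW$ for each $h\in H$, then $z^{H'}$ is $R$-spanning.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $z\in E$ is non-trivial, so its conjugates generate a dense subgroup. This gives $F$ and $R'$ for the single element $z$. The same choice works for a neighbourhood of $z$, and $E$ is compact.

(2) Let $H$ and $R'$ be given by (1) for the sets $O_x$. Consider the pairs $(z,(h')_{h\in H})\in E\times G^H$ such that each $O_x$ contains a word of length at most $R'$ in the elements $z^{h'}$. They form an open set containing $E\times\{(h)_{h\in H}\}$. As $E$ is compact, this set contains $E\times\prod_{h\in H}hW$ for some open subgroup $W\leqslant U$. Finally $\|z^{h'}\|\leqslant2\|h\|$, so any large $R$ will do.
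\end{proof}

From now on $R$, $H$ and $W$ are fixed as in Lemma \ref{lem:uniform}(2).

\subsection{The size of conjugacy classes}

For $L$ admissible and $z\in U$, define the subgroup
\[
C_L(z,m)=\{y\in L;\ [y,z]\in U_m\}.
\]
Its index in $L$ is the number of $L$-conjugates of $z$ modulo $U_m$.

\begin{prop}\label{prop:classes}
Let $L$ be admissible. There are $c>0$ and $C$ such that, for all $z\in E$ and all $m$,
\[
\log|L:C_L(z,m)|\geqslant c\,a_L(m)-C .
\]
\end{prop}

\begin{proof}
We may assume $m\geqslant R+R^2$. Let $K=L\cap\bigcap_{h\in H}C_L(z,m)^h$. For $y\in K$ and $h\in H$ we have $[y,z^h]\in U_m^{\,h}\leqslant U_{m-R}$. Since $z^H$ is $R$-spanning, Lemma \ref{lem:spanning} gives $K\leqslant U_{m-R-R^2}$. Therefore
\[
a_L(m-R-R^2)\leqslant\log|L:K|\leqslant\sum_{h\in H}\bigl(\log|L:L\cap L^h|+\log|L:C_L(z,m)|\bigr).
\]
The result follows from Lemma \ref{lem:growth}.
\end{proof}

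This contains the following known fact \cite{BEW11}.

\begin{coro}\label{cor:finite}
The group $U$ has no non-trivial finite normal subgroup.
\end{coro}

\begin{proof}
A non-trivial element of such a subgroup has open centralizer, and it has a conjugate $z\in E$. Then $|U:C_U(z,m)|$ is bounded. This contradicts Proposition \ref{prop:classes}, since $a(m)\to\infty$.
\end{proof}

\subsection{Groups of slow local growth}

The next argument is a dimension count, in the spirit of \cite{AV05}. Taking $L=U$ gives Theorem \ref{thm:alternative}(1).

\begin{theorem}\label{thm:random}
Suppose that $a$ is not exponential, and let $L\neq\{1\}$ be admissible. Then there is $d$ such that Haar-almost every $d$-tuple of elements of $L$ has trivial centralizer in $L$.
\end{theorem}

\begin{proof}
Let $c$ be given by Proposition \ref{prop:classes} and take $d\geqslant3/c$. Fix $r\geqslant1$. It suffices to show that the closed set $\mathcal{N}_r$ of tuples in $L^d$ centralized by some $z\in L\setminus U_r$ has measure zero.

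Let $z\in L\setminus U_r$ and $m\geqslant r$. Choose $g$ with $\|g\|<r$ and $z^g\in E$. Then $L\cap C_L(z,m)^g\leqslant C_L(z^g,m-r)$, so
\[
|L:C_L(z,m)|\ \geqslant\ |L\cap L^g:L\cap C_L(z,m)^g|\ \geqslant\ \frac{|L:C_L(z^g,m-r)|}{|L:L\cap L^g|}\ \geqslant\ 2^{\,c\,a_L(m-r)-C_r},
\]
where $C_r$ does not depend on $z$ or $m$. The subgroup $C_L(z,m)$ depends only on the coset $z(L\cap U_m)$. Hence $\mathcal{N}_r$ is covered by at most $2^{a_L(m)}$ Cartesian powers $C_L(z,m)^d$, and its measure is at most
\[
2^{\,a_L(m)-3a_L(m-r)+dC_r}.
\]
By Corollary \ref{cor:finite}, $a_L(m)\to\infty$. There are infinitely many $m$ with $a_L(m)\leqslant2a_L(m-r)$, because otherwise $a_L$, and hence $a$, would be exponential. Along these $m$ the bound tends to $0$.
\end{proof}

\section{Subgroups with a large normalizer}

In this section $a$ is superpolynomial. We study a subgroup $Z$ that is active at $o$ and is normalized by a subgroup of index at most $2^\lambda$ in $U$. The aim is to see that $Z$ is far from abelian within a ball whose radius is an arbitrarily small power of $\lambda$.

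\subsection{Commutators in a small ball}

\begin{prop}\label{prop:nonabelian}
Let $0<\varepsilon<1$. For all sufficiently large $\lambda$ the following holds, with $m=\lceil\lambda^\varepsilon\rceil$. If $A$ is an open subgroup of $U$ with $\log|U:A|\leqslant\lambda$, and $z\in E$, then $Z=\langle z^A\rangle$ satisfies $[Z,Z]\nleqslant U_m$.
\end{prop}

\begin{proof}
Suppose $[Z,Z]\leqslant U_m$. The constants in this proof do not depend on $z$, $A$ or $\lambda$.

Let $F$ and $R'$ be given by Lemma \ref{lem:uniform}(1) for the sets $O_x$ together with the cosets $hW$, $h\in H$. Put $k=|F|$ and $\rho=\max_{f\in F}\|f\|$. Let $\Gamma=\langle z^F\rangle$ and let $|g|$ denote word length in $z^F$, so that $\|g\|\leqslant2\rho|g|$. Among the words of length at most $R'$, choose a set $T$ of size $\Delta$ such that $To$ is the set of neighbours of $o$, and a set $H'$ as in Lemma \ref{lem:uniform}(2). The neighbours of $go$ are the vertices $gto$ with $t\in T$. So each vertex at distance $j$ from $o$ equals $go$ for some $g\in\Gamma$ with $|g|\leqslant R'j$.

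Define
\[
A_0=U\cap\bigcap_{f\in F}A^f,\qquad Y=\prod_{f\in F}(Z^f\cap A_0).
\]
Then $\log|U:A_0|\leqslant C\lambda$. Each $Z^f\cap A_0$ is normal in $A_0$ and abelian modulo $U_{m-\rho}$. By Fitting's theorem, the lower central series of $Y$ satisfies
\begin{equation}\label{eq:nilpotent}
\gamma_{k+1}(Y)\leqslant U_{m-\rho}.
\end{equation}

\medskip
Claim 1: For each $g\in\Gamma$ there is an open subgroup $A(g)\leqslant A_0$ such that $[b,g]\in Y$ for all $b\in A(g)$, and $\log|U:A(g)|\leqslant C(|g|+1)(|g|+\lambda)$.

Let $x=(z^f)^{\pm1}$ with $f\in F$. If $b$ and $b^x$ both lie in $A_0$, then $b^{-1}b^x=(x^{-1})^bx$ lies in $Z^f\cap A_0$, so $b^x\in bY$. Write $g$ as a word of length $|g|$, with prefixes $1=g_0,g_1,\dots,g_{|g|}=g$. Let $A(g)$ consist of those $b$ with $b^{g_i}\in A_0$ for all $i$. For such $b$ we get $b^g\in bY$. Moreover $A(g)$ is the intersection of the $|g|+1$ groups $U\cap g_iA_0g_i^{-1}$, each of index at most $\Delta^{2\rho|g|}|U:A_0|$ in $U$. This proves the claim.

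\medskip
Claim 2: There is an integer constant $K\geqslant1$ with the following property. If $1\leqslant j\leqslant\lambda$, $x\in U\setminus U_j$ and $a(q)>K\lambda^2$, then $[Y,x]\nleqslant U_{Kj+q}$.

The element $x$ is active at a vertex at distance less than $j$ from $o$. So there is $g\in\Gamma$ with $|g|\leqslant R'j$ and $x^g\in E$. The set $\{x^u;\ u\in gH'\}$ is then $R$-spanning. For $u\in gH'$ we have $|u|\leqslant2R'j$ and $\|u\|\leqslant C_1j$. Put
\[
A_1=U_1\cap\bigcap_{u\in gH',\ t\in T}A(utu^{-1})^u .
\]
The number of terms is bounded and $j\leqslant\lambda$, so Claim 1 gives $\log|U:A_1|\leqslant C_2\lambda^2$. Take $K\geqslant\max\{C_1+R^2,C_2\}$, and suppose that $[Y,x]\leqslant U_{Kj+q}$.

Let $b\in A_1$, $t\in T$ and $y=[b,t]$. As $b$ fixes $o$ and $to$, we have $y\in U$. For each $u\in gH'$ we can write $b=b_0^u$ with $b_0\in A(utu^{-1})$. Then $y=[b_0,utu^{-1}]^u\in Y^u$, and hence
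\[
[y,x^u]\in U_{Kj+q}^{\,u}\leqslant U_{q+R^2}.
\]
By Lemma \ref{lem:spanning}, $y\in U_q$. This holds for every $t\in T$, so $b\in U_q$ by Lemma \ref{lem:rigid}. Thus $A_1\leqslant U_q$ and $a(q)\leqslant K\lambda^2$. This contradiction proves the claim.

\medskip
Now let $q=\lceil\lambda^{\varepsilon/2}\rceil$, $n_0=1$ and $n_{i+1}=Kn_i+q$. Since $a$ is superpolynomial and $n_{k+1}\leqslant Cq$, for large $\lambda$ we have
\[
a(q)>K\lambda^2\qquad\text{and}\qquad n_{k+1}\leqslant\min\{\lambda,\ m-\rho\}.
\]
Claim 2 with $x=z$ gives $[Y,z]\nleqslant U_{n_1}$. As $U_{n_1}$ is normal in $U$, there is $x_1\in Y\setminus U_{n_1}$. Given $x_i\in\gamma_i(Y)\setminus U_{n_i}$ with $i\leqslant k$, Claim 2 gives $x_{i+1}\in\gamma_{i+1}(Y)\setminus U_{n_{i+1}}$. The element $x_{k+1}$ contradicts \eqref{eq:nilpotent}.
\end{proof}

\begin{prop}\label{prop:star}
Let $0<\varepsilon<1$. For all sufficiently large $\lambda$ the following holds, with $m=\lceil\lambda^\varepsilon\rceil$. Let $A$ be an open subgroup of $U$ with $\log|U:A|\leqslant\lambda$, and let $Z$ be a closed subgroup that is normalized by $A$ and active at $o$. Then $Z^*\nleqslant U_m$.
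\end{prop}

\begin{proof}
Use bars for images in $U/U_m$. If $Z^*\leqslant U_m$, then $\overline{Z}$ is the direct product of its centre and a semisimple group. Both factors are normalized by $A$. Proposition \ref{prop:nonabelian} shows that the centre lies in $\overline{U_1}$.

Let $S$ be the product of the non-abelian simple factors of $\overline{Z}$ that do not lie in $\overline{U_1}$. It is normalized by $A$, and it is non-trivial because $Z$ is active at $o$. A normal subgroup of $S$ is a product of simple factors of $S$, so $S\cap\overline{U_1}=\{1\}$ and $|S|\leqslant2^{a(1)}$. Choose $z\in Z$ with $1\neq\overline{z}\in S$. Then $z\in E$, and $\overline{z}$ has at most $|S|$ conjugates under $A$. Hence $\log|U:C_U(z,m)|\leqslant\lambda+a(1)$. Since $a(m)/\lambda\to\infty$, this contradicts Proposition \ref{prop:classes} for large $\lambda$.
\end{proof}

\subsection{Large actions on orbits}

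\begin{prop}\label{prop:orbits}
Let $0<\varepsilon<1$. For all sufficiently large $\lambda$ the following holds. Let $w$ be a vertex, let $A$ be an open subgroup of $G_{(w)}$ with $\log|G_{(w)}:A|\leqslant\lambda$, and let $Z$ be a closed subgroup that is normalized by $A$ and active at $w$. Suppose $D\geqslant2$ and
\[
\lambda^\varepsilon(\log D)^2\leqslant t\leqslant\lambda .
\]
Then there is $x\in B(w,t)$ such that the permutation group induced by $Z$ on the orbit $Zx$ has order greater than $2^D$.
\end{prop}

\begin{proof}
Put $\lambda'=\lambda(1+\log\Delta)$, $m=\lceil(\lambda')^{\varepsilon/2}\rceil$ and $h=\lceil C_0(\log D)^2\rceil$. For large $\lambda$ we have $(C_0+1)m\leqslant\lambda^\varepsilon$, and so $hm\leqslant t$.

We show by induction on $i\leqslant h$ that $Z^{[i]}$ is active at a vertex $x_i$ with $d(w,x_i)\leqslant i(m-1)$. Take $x_0=w$. Given $x_i$ with $i<h$, the group $A\cap G_{(x_i)}$ normalizes $Z^{[i]}$ and has index at most $\Delta^t2^\lambda\leqslant2^{\lambda'}$ in $G_{(x_i)}$. After conjugating $x_i$ to $o$, we may apply Proposition \ref{prop:star} with $\varepsilon/2$ and $\lambda'$. It shows that $Z^{[i+1]}$, which fixes $x_i$, does not fix $B(x_i,m)$ pointwise. This gives $x_{i+1}$.

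Thus $Z^{[h]}$ moves some $x\in B(w,t)$. The kernel of the action of $Z$ on $Zx$ is open and does not contain $Z^{[h]}$. By Lemma \ref{lem:length}, its index exceeds $2^D$.
\end{proof}

\section{Building free subgroups}

We keep the assumption that $a$ is superpolynomial. Following Ab\'ert \cite{Ab05}, we read a word one letter at a time and perturb the letters so that some vertex has a trajectory without repetitions. His argument needs the fixator of the points already visited to move the next point. We get a substitute by comparing sizes. The fixator of a few small balls has small index, so by Proposition \ref{prop:orbits} it cannot fix all candidates for the next point.

\begin{prop}\label{prop:word}
Let $\omega$ be a non-trivial reduced word in $d$ variables, let $y_1,\dots,y_d\in G$, and let $V$ be an open normal subgroup of $U$. Then $\omega$ takes a non-trivial value on $\Omega=Vy_1V\times\dots\times Vy_dV$.
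\end{prop}

\begin{proof}
Write $\omega=\omega_k\cdots\omega_1$, where each $\omega_j$ is a variable or the inverse of one. For $\mathbf{y}\in\Omega$, the \textbf{trajectory} of a vertex $w_0$ is given by $w_j=\omega_j(\mathbf{y})w_{j-1}$. Let $s$ be a large integer, and put $t_i=s^{3^{k-i}}$ for $0\leqslant i\leqslant k$, and $n=t_0$. The constants $C$ below may depend on $\omega$, $V$ and $y_1,\dots,y_d$, but not on $s$. Note that $\|\omega_j(\mathbf{y})\|$ does not depend on $\mathbf{y}\in\Omega$.

\medskip
Claim: For each $i\leqslant k$ there are $\mathbf{y}\in\Omega$ and a vertex $w_0$ with $d(o,w_0)\leqslant(i+1)n$ such that the group
\[
Z=\{v\in V;\ v\text{ fixes }w_i\text{ and fixes }B(w_j,t_i)\text{ pointwise for all }j<i\}
\]
is active at $w_i$.

\medskip
The case $i=k$ proves the proposition. Indeed, $Z$ then fixes all neighbours of $w_0$ and not all neighbours of $w_k=\omega(\mathbf{y})w_0$, so $w_k\neq w_0$.

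The group $V$ is non-trivial and fixes $o$, so it is active at some vertex $w_0$, chosen independently of $s$. This proves the case $i=0$. Now let $\mathbf{y}$, $w_0$ and $Z$ be as in the claim for some $i<k$. Put
\[
t=t_i,\qquad M=t_{i+1},\qquad g_j=\omega_j(\mathbf{y})\cdots\omega_1(\mathbf{y}),\qquad g=\omega_{i+1}(\mathbf{y}),
\]
with $g_0=1$. Then $t=M^3\leqslant n$ and $M\geqslant s$, so $n\leqslant2^M$ for large $s$. The vertices $w_j$ and $gw_i$ lie within distance $Cn$ of $o$.

\emph{A large orbit.} The group $A=U\cap G_{(w_0)}\cap\dots\cap G_{(w_i)}$ normalizes $Z$, and $\log|G_{(w_i)}:A|\leqslant Cn\leqslant n^2$. Take
\[
\lambda=n^2,\qquad\varepsilon=3^{-k}/4,\qquad D=(8\Delta)^M .
\]
For large $s$ we have $\lambda^\varepsilon(\log D)^2=s^{1/2}M^2(\log8\Delta)^2\leqslant t\leqslant\lambda$. By Proposition \ref{prop:orbits}, there is $x\in B(w_i,t)$ such that $Z$ induces a group of order greater than $2^D$ on $Zx$.

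\emph{A fixator of small index.} Let $\pi$ be a geodesic from $w_i$ to $x$. For a vertex $p$ of $\pi$ and $0\leqslant j\leqslant i$, put $p_j=g_jg_i^{-1}p$. Then $p_j\in B(w_j,t)$ and $p_i=p$. Let
\[
P=\{v\in V;\ v\text{ fixes }gw_i\text{ and fixes }B(p_j,M)\text{ pointwise for all }p\in\pi,\ j\leqslant i\}.
\]
There are at most $Cn$ balls here, all centred within distance $Cn$ of $o$. So $\log|U:P|\leqslant Cn(n+a(M))\leqslant C(2\Delta)^M$. For large $s$ this gives
\[
|Z:Z\cap P^g|\leqslant|U:U\cap U^g|\cdot|U:P|\leqslant2^D .
\]
Hence $Z\cap P^g$ acts non-trivially on $Zx$, and there is $u\in Z$ such that $P$ moves $gux$. The path $gu\pi$ runs from $guw_i=gw_i$, which $P$ fixes, to $gux$. Therefore $P$ is active at $gup$ for some vertex $p$ of $\pi$.

\emph{The perturbation.} Change the coordinate of $\mathbf{y}$ that occurs in $\omega_{i+1}$ so that the value of $\omega_{i+1}$ becomes $gu$. As $u\in V$, the new tuple $\mathbf{y}'$ is in $\Omega$. We check that $\omega_{j+1}(\mathbf{y}')p_j=p_{j+1}$ for all $j<i$. There are only two cases in which the value of $\omega_{j+1}$ has changed.
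\begin{itemize}
\item If $\omega_{j+1}=\omega_{i+1}$, the value changes from $g$ to $gu$, and $u$ fixes $p_j\in B(w_j,t)$.
\item If $\omega_{j+1}=\omega_{i+1}^{-1}$, the value changes from $g^{-1}$ to $u^{-1}g^{-1}$. Since $\omega$ is reduced, $j+1<i$, so $u$ fixes $p_{j+1}\in B(w_{j+1},t)$.
\end{itemize}
So the trajectory of $p_0$ under $\mathbf{y}'$ begins $p_0,\dots,p_i,gup$. The subgroup $P\leqslant V$ fixes the balls $B(p_j,M)$ pointwise for $j\leqslant i$, and is active at $gup$. Also $d(o,p_0)\leqslant(i+2)n$. Thus $\mathbf{y}'$ and $p_0$ satisfy the claim for $i+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alternative}(2)]
The sets $\Omega$ form a base for the topology of $G^d$. So for each non-trivial reduced word $\omega$, the open set on which $\omega\neq1$ is dense. There are countably many words, so the free tuples form a comeagre set. It is dense by Baire's theorem.
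\end{proof}

\section{Last comments}

\subsection{Proof of the Main Theorem}

Suppose $G\in\mathcal{S}$ has an open torsion subgroup. By van Dantzig's theorem, we may choose $U$ inside it. Then $U$ contains no free tuple, so by Theorem \ref{thm:alternative}(2) the local growth is not superpolynomial. In particular, it is not exponential.

By Theorem \ref{thm:wilson}, $U$ has a non-trivial closed normal subgroup that is either pro-$p$ for some prime $p$ or a Cartesian product of non-abelian finite simple groups. In the second case only finitely many simple factors are not contained in a given $U_n$. Their product is a finite normal subgroup of $U$, and it is non-trivial for large $n$. This contradicts Corollary \ref{cor:finite}. Hence $L=O_p(U)$ is non-trivial for some $p$.

By Lemma \ref{lem:Op} and Theorem \ref{thm:random}, some finitely generated subgroup $\Lambda\leqslant L$ has trivial centralizer in $L$. In particular $\Lambda\neq\{1\}$. By Theorem \ref{thm:zelmanov}, $\Lambda$ is a finite $p$-group, so it has non-trivial centre. This is a contradiction. \qed

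\begin{remark}
The same proof shows that no open subgroup of a group in $\mathcal{S}$ is locally nilpotent. In that case $U$ is pronilpotent, so some $O_p(U)$ is non-trivial, and again $\Lambda$ has non-trivial centre. Profinite Engel groups are locally nilpotent \cite{WZ92}, so no open subgroup is an Engel group either.
\end{remark}

\subsection{Discrete quotients and commensurated subgroups}

\begin{proof}[Proof of Corollary \ref{cor:quotient}]
The identity component of $G$ lies in every open subgroup, so it is torsion. It is a projective limit of connected Lie groups, so it is trivial. Having an open torsion subgroup passes to closed subgroups and Hausdorff quotients. By the Main Theorem, the third case of Theorem \ref{thm:CM} does not occur.
\end{proof}

Write $\mathrm{Res}(K)$ for the intersection of the open normal subgroups of $K$. If a t.d.l.c.~group has an open torsion subgroup, it follows that $\mathrm{Res}(K)\neq K$ for each of its non-trivial, closed, compactly generated subgroups $K$. Elementary groups have this property too; see \cite[Subsection 2.4]{Sil23}.

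The next two consequences do not mention topology. Recall that a subgroup is \textbf{commensurated} if it is commensurate with all its conjugates.

\begin{coro}
Let $\Gamma$ be a finitely generated group whose proper quotients are all finite, for instance a finitely generated simple group. Then every commensurated subgroup $\Lambda\leqslant\Gamma$ of finite exponent is finite or has finite index.
\end{coro}

\begin{proof}
Suppose $\Lambda$ has infinite index. Its normal core is then trivial, so $\Gamma$ embeds in $\mathrm{Sym}(\Gamma/\Lambda)$. The closure $G$ of $\Gamma$ is a non-compact, compactly generated t.d.l.c.~group, and the closure of $\Lambda$ is a compact open subgroup of finite exponent. By Corollary \ref{cor:quotient}, $G$ has an open normal subgroup $O$ of infinite index. As $\Gamma$ is dense, $\Gamma\cap O$ has infinite index in $\Gamma$, so it is trivial. But $\Lambda\cap O$ has finite index in $\Lambda$.
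\end{proof}

\begin{coro}
Let $\Gamma$ be a primitive permutation group whose point stabilizers have only finite orbits. If the point stabilizers have finite exponent, then they are finite.
\end{coro}

\begin{proof}
We may assume that the underlying set is infinite. In the closure $G$ of $\Gamma$, a point stabilizer $U$ is a compact open subgroup of finite exponent and infinite index. It is a maximal subgroup, so $G$ is compactly generated. By Corollary \ref{cor:quotient}, $G$ has an open normal subgroup $O$ of infinite index. Then $OU\neq G$, so $O$ is intransitive, and hence trivial by primitivity. Thus $G$ is discrete and $U$ is finite.
\end{proof}

\subsection{Further questions}

We used simplicity to make the conjugates of one element act transitively on the whole graph (Lemma \ref{lem:uniform}). To prove that a group is elementary, one must also treat chief factors that are not compactly generated, and there this step is not available.

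\begin{question}
Is every second countable t.d.l.c.~group with an open torsion subgroup elementary?
\end{question}

By Theorem \ref{thm:alternative}(2), a group answering the next question positively would satisfy $a(n)\leqslant n^k$ for some $k$ and infinitely many $n$.

\begin{question}
Can an open subgroup of a group in $\mathcal{S}$ satisfy a non-trivial law?
\end{question}

\end{document}
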